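\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\textnormal{D}}
\newcommand{\QG}{(\textnormal{QG})_m}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sS}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}

\title[Blow-up for the quasi-geostrophic equation]
{On finite time blow-up for the quasi-geostrophic equation with elliptic dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\alpha\in]0,2[$ we construct a Fourier multiplier comparable to $|\DD|^\alpha$ such that the unforced quasi-geostrophic equation with this dissipation blows up in finite time from smooth data. The nonlinearity is unchanged, and the exponent $2$ is optimal. In particular, adding dissipation to the critical or the sub-critical equation can destroy global regularity.
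\end{abstract}

\maketitle

\section{Introduction}

We consider, on the torus $\TT^2$ with zero mean or on $\RR^2$, the Cauchy problem
$$
\QG\left\lbrace
\begin{array}{l}
\partial_t\theta+v\cdot\nabla\theta+m(\DD)\theta=0,\qquad v=\nabla^\perp|\DD|^{\beta-2}\theta,\\
\theta_{|t=0}=\theta^0.
\end{array}
\right.
$$
The symbol $m$ is even and nonnegative, and $\beta\in[0,1]$. The value $\beta=1$ gives the quasi-geostrophic equation \cite{CMT}. The value $\beta=0$, which we treat only on $\TT^2$, gives the Euler equation in vorticity form.

Take $\beta=1$ and $m=|\xi|^\alpha$. Global regularity for $\alpha>1$ goes back to \cite{Res,CW}. The critical case $\alpha=1$ was settled by Kiselev, Nazarov and Volberg \cite{KNV} and by Caffarelli and Vasseur \cite{CV}. Abidi and Hmidi \cite{AH} extended it to large data in $\dot B^0_{\infty,1}(\RR^2)$. See \cite{CVi} for another proof and \cite{DKSV} for slightly weaker dissipations. To our knowledge it is open whether unforced smooth solutions can blow up for every $\alpha<1$.

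These global results use two properties of the dissipation: its order, and a maximum principle which comes from the sign of its kernel \cite{CC}. Only the order enters the energy estimates and the decay of dyadic blocks. It is therefore natural to ask which order guarantees regularity by itself. We show that the answer is $2$.

\begin{Theo}\label{Thm1}
Let $\beta=1$ and $0<\alpha<2$. There exist an even function $m$ on $\ZZ^2$ with
\begin{equation}\label{ell}
|\xi|^\alpha\le m(\xi)\le C|\xi|^\alpha
\end{equation}
and a real trigonometric polynomial $\theta^0$ such that the smooth solution of $\QG$ on $\TT^2$ has a finite lifespan $T^*$. Moreover
$$
\limsup_{t\to T^*}\|\theta(t)\|_{B^r_{\infty,\infty}}=\infty\qquad\hbox{for every } r>1-\alpha .
$$
If $\alpha>1$, then $m$ is the restriction of a symbol on $\RR^2\setminus\{0\}$ which satisfies \eqref{ell} and
\begin{equation}\label{symb}
|\nabla^k m(\xi)|\le C_k|\xi|^{\alpha-k}\qquad\hbox{for all }k\geq0,
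\end{equation}
and the result holds also on $\RR^2$, with a Schwartz datum. If $\alpha\le1$, then $m$ coincides with such a symbol on each of the four classes of $\ZZ^2/2\ZZ^2$.
\end{Theo}

By \eqref{ell}, $m(\DD)$ is $|\DD|^\alpha$ plus a nonnegative operator. Thus the critical equation, and every sub-critical equation with $\alpha<2$, becomes singular after a suitable amount of dissipation is \emph{added}. For $\alpha>1$ the supremum of $|\theta|$ itself blows up. Yet $\|\theta\|_{L^2}$ and $\|\theta\|_{\dot H^{-1/2}}$ both decrease, and \eqref{ell}--\eqref{symb} give the usual bound
$$
\|e^{-tm(\DD)}\Delta_qf\|_{L^p}\le Ce^{-ct2^{q\alpha}}\|\Delta_qf\|_{L^p},\qquad 1\le p\le\infty .
$$
For $\alpha<1$ we obtain unforced blow-up throughout the super-critical range, with a dissipation comparable to the standard one.

Theorem \ref{Thm1} is a special case of our second result, which gives the threshold for the whole family.

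\begin{Theo}\label{Thm2}
Let $\beta\in[0,1]$.
\begin{enumerate}
\item If $0<\alpha<1+\beta$, the conclusions of Theorem \ref{Thm1} hold, with $r>\beta-\alpha$.
\item If $m$ has polynomial growth and $|\xi|^{1+\beta}\le C(1+m(\xi))$, every solution with datum in $H^\infty$ is global and smooth.
\end{enumerate}
\end{Theo}

For $\beta=0$, this says that an elliptic dissipation of any order $\alpha<1$ can create a singularity in the $2$D Euler equation, although the inviscid equation has none.

The theorems do not settle the super-critical problem for the pure power $|\DD|^\alpha$. Our symbols are not radial, and the constant in \eqref{ell} is very large. For $\alpha\le1$ the dependence on parity is essential to our proof.

The closest earlier works modify the nonlinearity. Tao obtained blow-up for an averaged Navier--Stokes equation \cite{Tao1}, and for inviscid equations of quasi-geostrophic type with a modified velocity law \cite{Tao2}. Miller \cite{Mil} did so for the Euler and hypodissipative Navier--Stokes equations projected on a sparse set of modes. A projected quasi-geostrophic model is used in \cite{CLNZ} to study the radius of analyticity. We take from \cite{Tao1} the idea of a self-replicating transfer, delayed by the slow amplification of a tiny seed. Related mechanisms occur in the shell models of \cite{Pal,CDP}. That very strong damping imitates a Galerkin projection was observed in \cite{Fr}.

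In our construction $m$ is very large outside four geometric sequences of small discs. The wave packets carried by these discs are called $X_j,Y_j,Z_j,S_j$. The packet $X_j$ is unstable, and the instability concentrates $Y_j$ and $Z_j$ at one point. Because the discs of $X_j$ and $X_{j+1}$ are narrow in frequency, this single point transfers almost all the energy of $X_j$ to $X_{j+1}$, whose spatial extent is smaller. Almost nothing is lost, and this is why we reach the energy-critical order. Meanwhile $S_j$ produces the seed of a later instability, so that no force is needed.

Section 2 contains an energy identity, the proof of Theorem \ref{Thm2} (2) and an arithmetic lemma. In Section 3 we define $m$ and derive the equations of the packets. One step of the cascade is analysed in Section 4, and Section 5 completes the proof.

\section{Preliminaries}

We identify $\RR^2$ with $\mathbb C$ and write $\theta=\sum\hat\theta(\xi)e^{i\xi\cdot x}$. On $\RR^2$, sums over frequencies are integrals. Put
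$$
q(\xi)=|\xi|^{\beta-2},\qquad \mathsf C(\xi,\xi')=(\xi\wedge\xi')\big(q(\xi)-q(\xi')\big),\qquad \cA(\theta)=\sum|\xi|^\beta|\hat\theta(\xi)|.
$$
The equation reads
$$
(\partial_t+m)\hat\theta(\xi)=\tfrac12\sum_{\xi_1+\xi_2=\xi}\mathsf C(\xi_1,\xi_2)\hat\theta(\xi_1)\hat\theta(\xi_2).
$$

\begin{lem}\label{flux}
Let $W$ be a real even weight. Up to the constant in Plancherel's identity,
$$
\frac12\frac d{dt}\langle W(\DD)\theta,\theta\rangle+\langle (mW)(\DD)\theta,\theta\rangle=\sum_{\xi_1+\xi_2+\xi_3=0}\mathsf F_W\,\hat\theta(\xi_1)\hat\theta(\xi_2)\hat\theta(\xi_3),
$$
where $\mathsf F_W$ is symmetric. If $|\xi_1|\le|\xi_2|\le|\xi_3|$, then
$$
|\mathsf F_W|\le C|\xi_1|^{\beta}\sup_{|\xi|\le|\xi_3|}\big(|W|+|\xi||\nabla W|\big),\qquad
|\mathsf F_W|\le C|\xi_1|^{\beta-1}|\xi_2|\sup|W| .
$$
\end{lem}

\begin{proof}
Write $q_i=q(\xi_i)$ and $W_i=W(\xi_i)$. Symmetrization gives
$$
6\mathsf F_W=(\xi_1\wedge\xi_2)\big[(q_1-q_2)(W_3-W_2)+(q_2-q_3)(W_1-W_2)\big].
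$$
The second bound is immediate, and it implies the first when $|\xi_1|\ge|\xi_2|/2$. Otherwise we apply the mean value theorem to $W$ and $q$ between $\xi_2$ and $-\xi_3$.
\end{proof}

With $W=\langle\xi\rangle^{2s}$ we get $\frac d{dt}\|\theta\|_{H^s}\le C\cA(\theta)\|\theta\|_{H^s}$. The standard local theory follows. Each datum in $H^\infty$ has a unique maximal smooth solution, which depends continuously on the datum and persists as long as $\int\cA(\theta)\,dt$ is finite. Evenness is preserved.

\begin{proof}[Proof of Theorem \ref{Thm2} (2)]
Let $s_0=(1+\beta)/2$. The $L^2$ identity bounds $\theta$ in $L^2_{\rm loc}H^{s_0}$. Since $\sum_{|\xi|\le N}|\xi|^\beta|\hat\theta|\le CN^{s_0}\|\theta\|_{H^{s_0}}$, Lemma \ref{flux} and a dyadic decomposition give
$$
\tfrac d{dt}\|\theta\|^2_{H^s}+c\|\theta\|^2_{H^{s+s_0}}\le C\|\theta\|^2_{H^s}+C\|\theta\|_{H^{s_0}}\|\theta\|_{H^s}\|\theta\|_{H^{s+s_0}}.
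$$
Young's and Gronwall's inequalities conclude.
\end{proof}

We now choose the frequencies. Let $p$ be a large integer. By Hurwitz's theorem, the equation $z^p(1+z)=5+z$ has a root with
$$
p\log z=\log3+2\pi i+O(1/p).
$$
Set $\lambda=|z|$ and $h=\log\lambda$, so that $h\approx|z-1|\approx1/p$. Define
$$
\xi_X=1,\qquad \xi_Y=\frac{z+1}2,\qquad \xi_Z=\frac{z-1}2,\qquad \xi_S=\frac{z+3}2 .
$$
The numbers $\pm z^j\xi_F$, with $j\in\ZZ$ and $F\in\{X,Y,Z,S\}$, are the \emph{carriers}.

\begin{lem}\label{arith}
The carriers are distinct. Up to order, sign and multiplication by a power of $z$, the only vanishing sums of three carriers, repetitions allowed, are given by
\begin{equation}\label{triads}
\xi_X+\xi_Z=\xi_Y,\quad \xi_Y+\xi_Z=z\xi_X,\quad \xi_X+\xi_Y=\xi_S,\quad \xi_X+\xi_S=z^p\xi_Y .
\end{equation}
\end{lem}

\begin{proof}
The polynomial $t^{p+1}+t^p-t-5$ has no root in the closed unit disc, and its constant term is prime. Hence it is irreducible. By Hensel's lemma it has a $5$-adic root congruent to $-5$ modulo $25$. Every relation between carriers holds also for this root, so we may compute with it.

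The numbers $2\xi_F$ are then units, congruent to $2,-4,-6,-2$ modulo $25$, and $z$ has valuation one. This shows that the carriers are distinct. It also shows that, in a vanishing sum of three, the two smallest exponents of $z$ agree. So the relation reads $\xi_F\pm\xi_{F'}=\pm z^l\xi_{F''}$ with $l\ge0$.

If $l\le1$, the relation has degree at most two and is therefore a polynomial identity. Inspection gives the first three relations in \eqref{triads}. If $l\ge2$, the left side is nonzero and divisible by $25$. It must then be $\xi_X+\xi_S=z^p\xi_Y$.
\end{proof}

\section{The multiplier and the flux estimate}

From now on $0<\alpha<1+\beta$ and $\sigma=1+\beta-\alpha$. Let $Q=1$ if $\alpha>1$ and $Q=2$ otherwise. Fix $\gamma\in]0,\alpha/4]$, with $\gamma<\alpha-1$ if $Q=1$, and put
$$
\omega_j=\lambda^{-\gamma j}\ \ (j\le0),\qquad \omega_j=\lambda^{-3j}\ \ (j\ge0).
$$
Then
\begin{equation}\label{omega}
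\omega_{j-1}\ge\lambda^\gamma\omega_j,\quad \lambda^{j\alpha}\omega_j\le1,\quad \sum_j\lambda^{j\alpha}\omega_j<\infty,\quad \lambda^{j\alpha}\le\omega_j^{-4}\ \ (j\le0).
\end{equation}
We choose $p$ large, then $T$ large, then $\rho$ small. The other parameters are
$$
\nu=2\sigma h/T,\qquad R=\eps^{-1}=e^{T^2},\qquad K=e^{1/\rho^2}.
$$
Unless stated otherwise, $c$ and $C$ depend only on $\alpha$ and $\beta$, and $C_h$ may also depend on $p$. The symbol $o(1)$ refers to $\rho\to0$ with $p,T$ fixed, and $o_T(1)$ refers to $T\to\infty$ with $p$ fixed.

\subsection{Definition of $m$.}
The relative radii and the damping rates of the four families are
$$
r_X=r_S=1,\quad r_Y=r_Z=R,\qquad \nu_X=\nu_Y=\nu,\quad \nu_Z=1/\eps,\quad \nu_S=e^T/\eps .
$$
Let $B_{F,j}(r)=z^jB(\xi_F,r\rho r_F)$. Take smooth functions $\varphi_{F,j}$ and $\chi_{F,j}$ with values in $[0,1]$, deduced from the case $j=0$ by the similarity $z^j$, such that:
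\begin{itemize}
\item $\varphi_{F,j}=1$ on $B_{F,j}(1)$, with support in $B_{F,j}(1+\rho)$;
\item $\chi_{F,j}=1$ on $B_{F,j}(2)$, with support in $B_{F,j}(3)$, and $|\xi||\nabla\chi_{F,j}|\le C/\rho$.
\end{itemize}
If $Q=1$, let $\mathbf 1_F=1$. If $Q=2$, let $\mathbf 1_F$ be the indicator function of the class modulo $2$ of
$$
(1,0)\ \hbox{ for }X,\qquad (0,1)\ \hbox{ for }Y,\qquad (1,1)\ \hbox{ for }Z\hbox{ and }S.
$$
These classes are compatible with \eqref{triads}, and none of them is $(0,0)$. Fix $n_0$ with $\lambda^{n_0}\ge\rho^{-2}$ and define
\begin{equation}\label{defm}
m(\xi)=K|\xi|^\alpha+\sum_{F}\sum_{j\ge n_0}\mathbf 1_F(\xi)\big(\varphi_{F,j}(\xi)+\varphi_{F,j}(-\xi)\big)\big(\nu_F\lambda^{j\alpha}-K|\xi|^\alpha\big).
\end{equation}
For small $\rho$ the discs $\pm B_{F,j}(3)$ are disjoint. Hence $m$ is comparable to $|\xi|^\alpha$ and has the regularity required in Theorem \ref{Thm1}. We call \emph{channels} the sets $\pm\{\xi\in B_{F,j}(1+\rho):\mathbf 1_F(\xi)=1\}$. Outside the channels $m=K|\xi|^\alpha$.

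\subsection{Envelopes.}
All solutions below are real and even. Given $n\ge n_0$ and a time $t_n$, we renormalize by
$$
\theta(t,x)=\lambda^{n(\alpha-\beta)}\theta^{(n)}\big(\lambda^{n\alpha}(t-t_n),\bar z^nx\big).
$$
Then $\theta^{(n)}$ solves the same equation on $\Omega=\bar z^n\TT^2$ (or $\RR^2$), with the index $j$ in \eqref{defm} shifted to $j\ge n_0-n$. We write $\theta$ for $\theta^{(n)}$ until Section 5. All estimates are uniform in $n$.

Write $q_F=q(\xi_F)$ and put
$$
g=(\xi_Z\wedge\xi_X)(q_Z-q_Y),\qquad a=\frac{q_X-q_Y}{q_Z-q_Y},\qquad b=\frac{q_Y-q(z)}{q_Z-q_Y},
$$
$$
\mu=b/a,\qquad d=\mu(1-a)-(1+b).
$$
Both numerators equal $(2-\beta)h/2+O(h^2)$, and $q_Z\approx h^{\beta-2}$. Therefore
\begin{equation}\label{coef}
0<a,b\le Ch^2,\qquad \mu=1+O(h),\qquad d=O(h).
\end{equation}
Let $A_X=A_Y=(\eps g^2a)^{-1/2}$, $A_Z=1/g$ and $A_S=1$. We write the component of $\theta$ in the channel around $z^j\xi_F$ as
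$$
\lambda^{j(\alpha-\beta)}A_F\,e^{iz^j\xi_F\cdot x}F_j(t,y),\qquad y=\rho\bar z^jx .
$$
This defines the \emph{envelope} $F_j$, which is zero for $j<n_0-n$. Passing from $n$ to $n+1$ only shifts the index $j$. Evenness gives $F_j(-y)=\overline{F_j(y)}$, so $F_j(t,0)$ is real.

The function $|F_j|$ is periodic under $1/Q$ times the period lattice of $\Omega$. Norms of envelopes are taken in the variable $y$, on the centred square cell of this lattice. The cell exhausts $\RR^2$ as $\rho\to0$. For $\theta$ we use $\|\theta\|=\rho Q^{-1}\|\theta\|_{L^2(\Omega)}$. The above component then has norm $\lambda^{-j\sigma}|A_F|\|F_j\|$.

Let $[F_j]$ and $[F_j]_3$ be the $L^2$ and $H^3$ norms of the envelope of $\chi_{F,j}(\DD)\theta$, with the same normalization. They dominate the corresponding norms of $F_j$. Set
$$
\sx_j=[X_j],\quad \sz_j=[Z_j],\quad \sS_j=[S_j],\quad \sy_j^2=[Y_j]^2+(1-a)\eps[Z_j]^2 ,
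$$
and define $\sy'_j,\sz'_j$ in the same way with $[\,\cdot\,]_3$. The rest of the solution is measured by
$$
\mathcal O_j^2=\lambda^{2j\sigma}\Big\langle\psi(\lambda^{-j}|\DD|)\Big(1-\sum_{F,l,\pm}\chi_{F,l}^2(\pm\DD)\Big)\theta,\theta\Big\rangle ,
$$
where $\psi\ge0$ is supported in $[1/2,2]$ and equals $1$ on $[1,\lambda]$. Finally, $\theta_{\ge j}$ is the part of $\theta$ at frequencies $|\xi|\ge\lambda^j$, $P_r$ is the projection on the frequencies $|\xi|\le r$ of $\RR^2$, and $\partial_j=\lambda^{-j\alpha}\partial_t$.

\subsection{The envelope system.}
To state the limiting equations we fix $j$, drop it from the notation, and put
$$
X^+(y)=\lambda^{\alpha-\beta}X_{j+1}(\bar zy),\qquad Y^+(y)=\lambda^{p(\alpha-\beta)}Y_{j+p}(\bar z^py).
$$
The \emph{envelope system} is posed in $L^2(\RR^2)$, each $F_j$ having its spectrum in the disc of radius $r_F$. It consists of the equations
\begin{align}
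\eps\,\partial_jZ&=-Z+P_R(\bar XY+\mu X^+\bar Y),\label{eqZ}\\
\eps e^{-T}\partial_jS&=-S+e^{-T}P_1(c_1XY+c_2\bar XY^+),\label{eqS}
\end{align}
and of equations for $X_j$ and $Y_j$. In the latter, the damping terms are $-\nu X_j$ and $-\nu Y_j$, and each generation $j$ contributes the following nonlinear terms:
\begin{equation}\label{eqXY}
\begin{aligned}
\hbox{to }\partial_jX&:\ -P_1(\bar ZY)+P_1(c_4\bar YS+c_5\bar SY^+),\\
\hbox{to }\partial_jX^+&:\ P_\lambda(ZY),\\
\hbox{to }\partial_jY&:\ P_R\big((1-a)XZ-(1+b)X^+\bar Z\big)+c_6\bar XS,\\
\hbox{to }\partial_jY^+&:\ c_3XS .
\end{aligned}
\end{equation}
All these coefficients are obtained by evaluating $\mathsf C$ on \eqref{triads}, using $\xi_Z\wedge\xi_X=\xi_Z\wedge\xi_Y=\xi_Z\wedge z$. The $c_i$ are real and bounded by $C_h$. The two that matter are nonzero and independent of $T$:
$$
c_1=\mathsf C(\xi_X,\xi_Y)/(g^2a),\qquad c_3=\mathsf C(\xi_X,\xi_S).
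$$

\begin{prop}\label{red}
Let $N_j=\lambda^{-j\sigma}\omega_j$. Consider a sequence $\rho\to0$ and smooth solutions on $[0,\bar t]$, $\bar t\le2T$, such that $\|\theta_{\ge j}\|\le MN_j$ for all $j$, with $M$ independent of $\rho$.

{\rm(i)} We have $\mathcal O_j(t)\le\mathcal O_j(0)+o(1)\omega_j$, and
\begin{align}
\partial_j\sx_j&\le C(\sy_j\sz_j+\sy_{j-1}\sz_{j-1})+C_h\sS_j(\sy_j+\sy_{j+p}),\label{ix}\\
\partial_j\sy_j&\le C(\sx_j+h\sx_{j+1})^2\sy_j+C_h(\sx_j\sS_j+\sx_{j-p}\sS_{j-p}),\label{iy}\\
\partial_j\sy'_j&\le C(\sx_j+\sx_{j+1})^2\sy'_j+C_h(\sx_j\sS_j+\sx_{j-p}\sS_{j-p}),\label{iy3}\\
\eps\,\partial_j\sz_j&\le-\sz_j+C(\sx_j+\sx_{j+1})\sy_j,\label{iz}\\
\eps e^{-T}\partial_j\sS_j&\le-\sS_j+C_he^{-T}\sx_j(\sy_j+\sy_{j+p}).\label{is}
\end{align}
Inequality \eqref{iz} holds also for $\sz'_j,\sy'_j$. Each inequality, written for the square of its unknown, holds up to a remainder which is $o(1)\omega_j^2$ in $L^1(0,\bar t)$, uniformly in $j$. Its consequences by Gronwall's lemma thus hold up to $o(1)\omega_j$.

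{\rm(ii)} Along a subsequence, the $F_j$ converge locally uniformly to a solution $(F_j^\infty)$ of the envelope system.

{\rm(iii)} Define the defects $\tilde\sx_j,\tilde\sy_j,\tilde\sz_j,\tilde\sS_j$ by replacing $[F_j]^2$ with $([F_j]^2-\|F_j^\infty\|^2)_+$. For each $j$ they satisfy \eqref{ix}, \eqref{iy}, \eqref{iz} and \eqref{is}, up to $o(1)$.
\end{prop}

\begin{proof}
In Steps 1, 2 and 4, constants may depend on $p,T,M$ but not on $\rho$. Let $\theta^\circ$ be the part of $\theta$ outside the channels, let $\ell=e^{-1/\rho}$, and let $\theta^{\rm lo}$ be the part at frequencies $|\xi|<\ell$. We call a quantity \emph{negligible} if it is $O(\rho^k)$ for every $k$.

\medskip
{\it Step 1: the modes outside the channels.}
By the Cauchy--Schwarz inequality, the annulus $|\xi|\approx\lambda^j$ contributes at most $C\rho^{-1}\lambda^{j\alpha}\omega_j$ to $\cA(\theta)$. The channels in this annulus fill a fraction $O(\rho^2)$ of it. Hence
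$$
\cA(\theta)\le C/\rho,\qquad \cA(\theta-\theta^\circ)\le C,\qquad \cA(\theta^{\rm lo})\le C\rho^{-1}\ell^{\alpha-\gamma}.
$$
Lemma \ref{flux} with a smooth high-pass weight gives
\begin{equation}\label{diss}
\int_0^{\bar t}\|m^{1/2}(\DD)\theta_{\ge j}\|^2dt\le CN_j^2\Big(1+\int_0^{\bar t}\cA(\theta)\,dt\Big).
\end{equation}
Since $m=K|\xi|^\alpha$ outside the channels, we deduce
$$
\int_0^{\bar t}\|(\theta^\circ-(\theta^\circ)^{\rm lo})_{\ge j}\|^2dt\le C(\rho K\ell^\alpha)^{-1}N_j^2 .
$$
Thus $\int\cA(\theta^\circ)\,dt$ is negligible, and the right side of \eqref{diss} is at most $CN_j^2$.

\medskip
{\it Step 2: classification of the interactions.}
Each quantity in (i) comes from a weight $W$ supported in $|\xi|\ge c\lambda^j$, with $|W|\le C$ and $|\xi||\nabla W|\le C/\rho$. Apply Lemma \ref{flux}, ordering $|\xi_1|\le|\xi_2|\le|\xi_3|$. By Step 1, the triples with $|\xi_1|<\ell$, and those with a frequency outside the channels, contribute a negligible multiple of $N_j^2$ in $L^1_t$.

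Suppose now that the three frequencies lie in channels. Since $|\xi_3|\le2|\xi_2|$, the carriers of $\xi_2$ and $\xi_3$ form one of finitely many pairs, up to a power of $z$. If these two carriers are not opposite, then $|\xi_1|\ge c|\xi_3|$, and for small $\rho$ the three carriers have sum zero. By Lemma \ref{arith} we are in one of the cases \eqref{triads}.

There remain the triples in which $\xi_2$ and $\xi_3$ have opposite carriers, of some generation $l$. If $Q=2$ there are none, because $\xi_1$ would lie in the class $(0,0)$. If $Q=1$, then $|\xi_1|\le C\rho\lambda^l$. Put $\delta=\alpha-1-\gamma>0$. Summing over the channels,
$$
\sum_{|\xi_1|\le C\rho\lambda^l}|\xi_1|^{\beta-1}|\hat\theta(\xi_1)|\le C\sum_{\lambda^i\le C\rho\lambda^l}\lambda^{i(\alpha-1)}\omega_i\le C(\rho\lambda^l)^\delta .
$$
We use the second bound of Lemma \ref{flux}, the inequality $\lambda^{l(1+\delta)}\le1+\lambda^{l\alpha}$ and \eqref{diss}. These triples contribute $O(\rho^\delta N_j^2)$ in $L^1_t$.

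\medskip
{\it Step 3: proof of {\rm(i)}.}
The weight of $\mathcal O_j$ vanishes on the channels, which gives the first assertion. For the other weights only the interactions \eqref{triads} are left. Replacing $\mathsf C$ by its value at the carriers costs $O(\rho)\lambda^{j\alpha}\omega_j^3=o(1)\omega_j^2$. Moreover $m\ge\nu_F\lambda^{j\alpha}$ on the support of $\chi_{F,j}$. So $[F_j]^2$ and $[F_j]_3^2$ satisfy, as inequalities, the energy identities of the envelope system.

The derivatives of $X_j$ and $S_j$ of any fixed order are bounded in $L^2\cap L^\infty$ by $C\sx_j$ and $C\sS_j$. This gives \eqref{ix}, \eqref{iz} and \eqref{is}. It gives \eqref{iy3} after Young's inequality. For \eqref{iy}, the terms of $\frac12\partial_j\sy_j^2$ which involve $Z$ add up to
$$
{\rm Re}\int\bar Z\big(2(1-a)\bar XY+dX^+\bar Y\big)\,dy-(1-a)\sz_j^2 ,
$$
and $d=O(h)$.

\medskip
{\it Step 4: proof of {\rm(ii)}.}
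Let $\hat\phi$ be smooth and compactly supported in the open disc of radius $r_F$. The integral $\int_{\RR^2}F_j\bar\phi\,dy$ is the pairing of $\theta$ with a wave packet $\Phi$ whose spectrum lies in the channel. On this spectrum $m=\nu_F\lambda^{j\alpha}$. The packet $\Phi$ is a sum of translates of one Schwartz function, centred at the points of $1/Q$ times the period lattice.

The velocity $v^{\rm lo}$ of $\theta^{\rm lo}$ is odd and periodic, so it vanishes at these points. Its gradient, like $\nabla\theta^{\rm lo}$, is bounded by $\cA(\theta^{\rm lo})$. Hence the terms of the equation which contain $\theta^{\rm lo}$ have a negligible pairing with $\Phi$. By Step 1, so do in $L^1_t$ the other terms which contain $\theta^\circ$. Interactions between channels are classified as in Step 2. It follows that the envelope system holds when tested against $\phi$, up to $o(1)$ in $L^1_t$.

The envelopes are bounded in $L^2$ of the cell and in every $C^k$, and their pairings with $\phi$ are equicontinuous in time. Ascoli's theorem and a diagonal argument give the convergence. The products pass to the limit, since $\phi$ decays.

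\medskip
{\it Step 5: proof of {\rm(iii)}.}
Subtract the energy identities of the limit from the inequalities of Step 3. Every cubic term is the integral over the cell of a product of three envelopes, one of which is of type $X$. On a fixed large disc this integral converges. Outside the disc, the $L^2$ norm of each envelope is at most its defect plus an arbitrarily small amount. By band limitation, the same holds for the supremum of the factor of type $X$, up to a constant $C$. So the difference of the cubic terms is bounded by the product of the defects, with the same coefficient, plus $o(1)$. Dominated convergence in time concludes.
\end{proof}

\section{One step of the cascade}

Put
$$
\kappa=\frac1{4\pi},\qquad L=\log\log T,\qquad \eta=T^{-1/2}e^{-T},
$$
$$
\Lambda_0=e^{L^2},\qquad \Lambda_j=L^{p-j}\quad(1\le j<p).
$$
Let $\kappa\,\mathsf e$ be the kernel of $P_1$. Thus $\mathsf e(y)=2J_1(|y|)/|y|$, $\mathsf e(0)=1$ and $\|\mathsf e\|^2=1/\kappa$. The function $\mathsf e^2$ has a strict and nondegenerate global maximum at the origin.

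Two more constants, $\vartheta$ small and $C_0$ large, depend only on $\alpha,\beta$ and are chosen before $p$. For $j\le-2$ set
$$
\delta_j=\omega_j\exp\big(-\vartheta T(1+\omega_j^{-1})/8\big).
$$
We say that $\theta$ satisfies (H) if, with $u_0=X_0(0,0)$, the following conditions hold. All of them except (H4) are imposed at $t=0$.
\begin{itemize}
\item[(H1)] $\mathcal O_j\le\omega_j$ and $\sS_j\le\eps^{-1/2}\omega_j$ for all $j$.
\item[(H2)] $\sx_0^2\le u_0^2/\kappa+h^2$.
\item[(H3)] $\sx_j\le C_0h\omega_j$ for $j\le-1$, and $\sy_j\le\delta_j$ for $j\le-2$.
\item[(H4)] $\sy_{-1}(t)\le e^{-(L+t)/2}$ and $\sS_{-1}(t)\le\eta e^{-(L+t)/2}$ for $0\le t\le\vartheta T$, as long as the solution exists.
\item[(H5)] $\sx_j\le e^{-T}\omega_j$ for $j\ge1$, and $\sy_j'\le e^{-5T/4}\omega_j$ for $j\ge p$.
\item[(H6)] $\sy'_j\le\Lambda_j\eta$ and $|Y_j(0,0)|\ge\eta/\Lambda_j$ for $0\le j<p$.
\end{itemize}
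In words, $X_0$ is close to a multiple of $\mathsf e$, the next $p$ seeds are in place, and everything else is small.

\begin{prop}\label{step}
Assume {\rm(H)} and $u_0\in[1,2]$. There is a first time $\tau_*$ at which $\kappa\int_0^t\|Y_0\|^2=h^2$, and $\|Y_0(\tau_*)\|>0$. Put $\tau=\tau_*+L$. Then $T/5\le\tau\le3T/2$, and the solution is smooth on $[0,\tau+\vartheta T]$. The solution renormalized once more at time $\tau$ satisfies {\rm(H)}, with $u_0$ replaced by
\begin{equation}\label{map}
u_0\exp\big(\sigma h(1-2u_0^{-2})+O(h^2)\big).
\end{equation}
\end{prop}

\begin{proof}
Fix $p$ and $T$. It suffices to prove the assertions along a subsequence of an arbitrary sequence of solutions with $\rho\to0$. Let $[0,\bar t]$ be the largest subinterval of $[0,\min(2T,\tau+\vartheta T)]$ on which
\begin{equation}\label{B}
\begin{gathered}
\mathcal O_j\le2\omega_j,\qquad \sS_j\le2\eps^{-1/2}\omega_j,\qquad \sx_0,\sx_1,\sy_0\le100,\\
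\sx_j\le2C_0h\omega_j\ \ (j\le-1),\qquad \sy_j\le2\omega_je^{-\vartheta T/8}\ \ (j\le-2),\\
\sy_{-1}\le2e^{-(L+t)/2}+e^{-\vartheta T/8},\qquad \sx_{j+1},\sy'_j\le e^{-3T/4}\omega_j\ \ (j\ge1).
\end{gathered}
\end{equation}
These bounds control $\cA(\theta)$, so the solution is smooth on $[0,\bar t]$. They also allow us to apply Proposition \ref{red}, whose errors $o(1)$ we omit. All estimates below are made on $[0,\bar t]$. They improve \eqref{B} strictly, and so they show that $\bar t=\tau+\vartheta T$.

\medskip
{\it Step 1: the inactive packets.}
Let $\zeta_j=\lambda^{j\alpha}\int_0^{\bar t}\sz_j$ and $\varsigma_j=\lambda^{j\alpha}\int_0^{\bar t}\sS_j$. Duhamel's formula in \eqref{iz} and \eqref{is} gives
\begin{align*}
\zeta_j&\le C\min(\eps,T\lambda^{j\alpha})^{1/2}\sy_j(0)+C\lambda^{j\alpha}\int(\sx_j+\sx_{j+1})\sy_j,\\
\varsigma_j&\le C\min(\eps,Te^{-T}\lambda^{j\alpha})^{1/2}\omega_j+C_he^{-T}\lambda^{j\alpha}\int\sx_j(\sy_j+\sy_{j+p}).
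\end{align*}
With \eqref{omega} and \eqref{B}, and using (H4) for $j=-1$, we find
\begin{equation}\label{zs}
\begin{array}{lll}
j\le-2:&\zeta_j\le CTe^{-\vartheta T/8},&\varsigma_j\le C_hTe^{-T/2},\\[2pt]
j=-1:&\zeta_j\le Ce^{-L/2},&\varsigma_j\le C\eta e^{-L/2},\\[2pt]
j\ge1:&\zeta_j\le CTe^{-3T/4},&\varsigma_j\le e^{-3T/2}.
\end{array}
\end{equation}
We also get $\varsigma_j\le e^{-T-\vartheta T/9}$ for $-p<j\le-2$, and
\begin{equation}\label{s0}
\int_0^t(\sS_0+\sS_{-p})\le e^{-T-\vartheta T/9}+C_he^{-T}\int_0^t\sy_0 .
\end{equation}

By \eqref{is}, the increase of $\sS_j$ is at most
$$
C_he^{-T}\omega_j^2\min(1,Te^T\lambda^{j\alpha}/\eps)=o_T(1)\,\eps^{-1/2}\omega_j .
$$
By \eqref{ix}, the increase of $\sx_j$ is $o_T(1)\omega_j$ for $j\le-1$, and $o_T(1)e^{-T}\omega_j$ for $j\ge2$. By \eqref{iy3}, $\sy'_j\le(1+o_T(1))e^{-5T/4}\omega_j$ for $j>p$.

For $j\le-1$, the Gronwall exponent in \eqref{iy} is at most $CC_0^2h^2T/\omega_j$, and the integral of the source is at most $C_hTe^{-T/2}\omega_j$. On the other hand
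$$
\delta_{j-1}=\lambda^\gamma\delta_j\exp\big(\vartheta T(1-\lambda^{-\gamma})/(8\omega_j)\big),\qquad 1-\lambda^{-\gamma}\ge\gamma h/2 .
$$
For small $h$ we conclude that $\sy_j\le\lambda^{-\gamma/2}\delta_{j-1}$ when $j\le-2$. Starting instead from (H4) at time $\vartheta T$, we get $\sy_{-1}\le e^{-\vartheta T/4}\le\delta_{-2}$ for $t\ge\vartheta T$.

Finally let $2\le j<p$. By \eqref{iy3} and \eqref{zs}, $\sy'_j\le2\Lambda_j\eta$. In the limiting equation for $Y_j(t,0)$, the damping has integral $O(h)$ and the other terms have integral at most $C_h\eta e^{-L/2}$. Hence $|Y_j(t,0)|\ge\eta/(4\Lambda_j)$. Note that $\Lambda_{j-1}\ge L\Lambda_j$.

Since $\omega_{j-1}\ge\lambda^\gamma\omega_j$, all these estimates improve \eqref{B} and give the corresponding parts of (H) after the shift. It remains to study $X_0$, $X_1$, $Y_0$, $Z_0$, $S_0$, and the seeds $Y_1$, $Y_p$.

\medskip
{\it Step 2: the defects.}
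From now on capital letters denote the limits, and $X,Y,Z,S,X^+,Y^+$ refer to $j=0$. Since $\langle X,\mathsf e\rangle=X(0)/\kappa$, condition (H2) gives
$$
\|X(0)-u_0\mathsf e\|\le h,\qquad \tilde\sx_0(0)\le h .
$$
As long as $\tilde\sx_0,\tilde\sx_1\le2h$, part (iii) of Proposition \ref{red} and \eqref{s0} give $\tilde\sy_0\le C_hTe^{-T+Ch^2T}$. We insert this in \eqref{iz}, \eqref{is} and \eqref{ix}, bounding the defects of the inactive packets by their full norms. The result is
\begin{equation}\label{def}
\tilde\sx_0\le h+o_T(1),\qquad \tilde\sx_1\le2e^{-T},\qquad \tilde\sy_0\le e^{-3T/4}
\end{equation}
on the whole interval. Moreover $\int\tilde\sS_0\le e^{-3T/2}$, and $\tilde\sS_0(t)\le e^{-3T/2}$ for $t\ge1$. So it is enough to study the limit.

\medskip
{\it Step 3: a pointwise equation.}
By \eqref{iy3} and \eqref{B}, $\|Y\|_{H^3}\le e^{CT}$ and $\int\|Z\|_{H^3}\le e^{CT}$. Consequently the time derivative of $\bar XY+\mu X^+\bar Y$ is bounded by $e^{CT}$ in $L^1_tH^2$. Now $1-P_R$ has norm at most $1/R$ from $H^3$ to $H^2$, and $\eps=1/R=e^{-T^2}$. So \eqref{eqZ} and \eqref{eqS} give
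\begin{equation}\label{slave}
Z=\bar XY+\mu X^+\bar Y,\qquad S=e^{-T}P_1(c_1XY+c_2\bar XY^+),
\end{equation}
up to errors bounded by $e^{-T^2/3}$ in $L^1_tH^2$. Substituting in \eqref{eqXY} and using \eqref{s0}, we obtain
\begin{equation}\label{pt}
\partial_tY=\big((1-a)|X|^2-\mu(1+b)|X^+|^2-\nu\big)Y+dXX^+\bar Y+f,
\end{equation}
where
\begin{equation}\label{f}
\int_0^t\|f\|_{H^2}\le e^{-T-\vartheta T/10}+C_he^{-T}\int_0^t\|Y\| .
\end{equation}
The same computation applies to $Y_1$, and there the last term of \eqref{f} is absent.

Let $Y^*$ solve \eqref{pt} with $f=0$ and with the same initial value $G=Y(0)$. By (H6), $|G(y)/G(0)-1|\le C\Lambda_0^2|y|$. The number $G(0)$ is real, and its sign plays no role, so we take it positive.

\medskip
{\it Step 4: growth and concentration.}
Let $t\le\tau_*$. By \eqref{eqXY}, \eqref{slave} and Step 1,
\begin{equation}\label{near}
\|X(t)-u_0e^{-\nu t}\mathsf e\|\le Ch,\qquad \|X^+(t)\|\le C\int_0^t\|Y\|^2+Ce^{-T}.
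\end{equation}
Thus $|X|^2$ is even and $O(h)$-close in $C^2$ to $u_0^2\mathsf e^2$. Define
$$
\Psi(t,y)=\int_0^t\big((1-a)|X|^2-\nu\big)\,dt',\qquad \Psi_0(t)=\Psi(t,0).
$$
Then
\begin{equation}\label{Psi}
\Psi_0'=u_0^2+O(h),\qquad c\min(|y|^2,1)\le\partial_t(\Psi_0-\Psi)\le C|y|^2 .
\end{equation}

Suppose for the moment that $\int_0^t\|X^+\|\le1$. At each point $y$, the propagator of \eqref{pt} from time $s$ to time $t$ then multiplies moduli by a factor comparable to $e^{\Psi(t,y)-\Psi(s,y)}$. Since $e^{-\Psi_0}$ decreases, \eqref{f} remains true with this weight inserted in both integrals. Gronwall's lemma yields
$$
|Y^*|\approx|G|e^{\Psi},\qquad \|Y\|\le C\Lambda_0\eta e^{\Psi_0},\qquad \|Y-Y^*\|\le Ce^{\Psi_0-T-\vartheta T/10}.
$$
For $t\le T/8$ this gives $\|Y\|\le e^{-T/3}$. For $t\ge T/8$, \eqref{Psi} and Gaussian integration give
\begin{equation}\label{gauss}
\|Y\|\approx\|Y^*\|\approx G(0)T^{-1/2}e^{\Psi_0},\qquad \int_{|y|\le T^{-1/3}}|Y^*|\approx T^{-1/2}\|Y^*\| .
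\end{equation}
The implicit constants do not depend on $\Lambda_0$. Because the growth is exponential, \eqref{near} gives $\int_0^t\|X^+\|\le Ch^2$, which justifies our supposition. It also follows that $\tau_*$ is reached, with $\|Y(\tau_*)\|\approx h$ and $\Psi_0(\tau_*)=T+O(\log T)$. Therefore
\begin{equation}\label{tau}
\tau_*=(u_0^{-2}+O(h))T .
\end{equation}

Fix $r_0\in]0,1]$ such that $\mathsf e\ge0.99$ on $|y|\le2r_0$. For $|y|>r_0$ the growth rate is at most $\Psi_0'-c$, and $\|G\|+\int\|f\|\le C_hTe^{-T}$. Hence there is $c_*\in]0,1/4[$, independent of $\vartheta$, such that
\begin{equation}\label{tail}
\|Y(t)\|_{L^2(|y|>r_0)}\le e^{-c_*T}\qquad(t\le\tau_*).
\end{equation}

On $[\tau_*,\tau]$ the coefficients of \eqref{pt} are bounded by $C$. So moduli change at most by a factor $e^{CL}$, which is smaller than any positive power of $T$. Moreover $XX^+$ is real at the origin, so that
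$$
|\partial_t\arg Y^*|\le C\|X^+\|\,(|\arg Y^*|+|y|).
$$
We conclude that, for $T/8\le t\le\tau$,
\begin{equation}\label{conc}
\begin{gathered}
\|Y-Y^*\|+\|Y^*\|_{L^2(|y|>T^{-1/3})}\le T^{-3}\|Y^*\|,\\
|\arg Y^*|\le T^{-1/4}\quad\hbox{on }|y|\le T^{-1/3}.
\end{gathered}
\end{equation}

\medskip
{\it Step 5: the transfer.}
Put
$$
u=X(t,0),\qquad u^+=X^+(t,0),\qquad w=u+\mu u^+,\qquad E=\kappa\|Y^*\|^2 ,
$$
and $t_0=\tau_*-\sqrt T$. At time $t_0$ both $E$ and $\|X^+\|$ are $O(e^{-\sqrt T})$. By \eqref{slave} and \eqref{conc}, the products $\bar ZY$ and $ZY$ are close to $wE/\kappa$ times the Dirac mass at the origin. More precisely, on $[t_0,\tau]$,
\begin{gather*}
\partial_tX=-wE\,\mathsf e,\qquad \partial_tX^+=\lambda^2wE\,\mathsf e(\lambda\,\cdot),\\
E'=2w\big((1-a)u-(1+b)u^+\big)E,
\end{gather*}
up to errors which are $O(T^{-1/5})$ in $L^1_t$, with values in $L^2$ for the first two equations. These errors include the damping, since $\nu(\tau-t_0)\le T^{-1/2}$.

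Let $u_*=u(t_0)$ and $U(t)=\int_{t_0}^twE$. Up to $O(T^{-1/5})$,
$$
X=X(t_0)-U\mathsf e,\qquad X^+=\lambda^2U\mathsf e(\lambda\,\cdot),\qquad E=\Pi(U),
$$
where
$$
\Pi(U)=2(1-a)u_*U-\big(1-a+(1+b)\lambda^2\big)U^2 .
$$
In particular $\sx_0,\sx_1,\sy_0\le50$ and $w=u_*+O(h)$. We have $U'=w\Pi(U)+O(T^{-1/5})$ and $U(\tau_*)\approx h^2$. So $U$ converges to the positive root $U_\infty$ of $\Pi$:
$$
|U(t)-U_\infty|\le C_he^{-c(t-\tau_*)}+CT^{-1/5}\qquad(\tau_*\le t\le\tau).
$$
By \eqref{coef},
$$
\lambda^2U_\infty=\frac{2\lambda^2}{1+\lambda^2}\,u_*\big(1+O(h^2)\big)=\lambda u_*\big(1+O(h^2)\big),\qquad u_*-U_\infty=O(h).
$$
At time $\tau$ we therefore have $\sx_0\le Ch$. This constant does not depend on $C_0$, and it determines our choice of $C_0$. We also have
$$
\|X_1(\tau)-\lambda^{\beta-\alpha+2}U_\infty\mathsf e\|=o_T(1).
$$
With \eqref{def}, this gives (H2) after the shift. Finally, Step 1 and \eqref{tau} give
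$$
u_*=u_0e^{-\nu t_0}+o_T(1)=u_0\exp\big(-2\sigma hu_0^{-2}+O(h^2)\big).
$$
This proves \eqref{map}.

\medskip
{\it Step 6: extinction of $Y_0$.}
There is a time $t_1=\tau_*+C_h$ such that, on $[t_1,\tau]$, we have $\|X\|\le Ch$ and $X^+$ is within $Ch$ of $u_0\mathsf e(\lambda\,\cdot)$. These bounds persist after $\tau$ as long as $\int_\tau^t\|Y\|^2\le h$. While they hold, the growth rate of $|Y|$ in \eqref{pt} is at most $-0.8$ on $|y|\le r_0$, and at most $C$ elsewhere.

Choose $\vartheta$ so small that $(C+3)\vartheta<c_*$. By \eqref{f}, \eqref{gauss}, \eqref{tail} and \eqref{conc}, we obtain for $0\le t\le\tau+\vartheta T$
\begin{equation}\label{ext}
\begin{gathered}
\|Y\|\le C_he^{-0.8|t-\tau_*|}+e^{-2\vartheta T},\qquad \|Y\|_{L^2(|y|>r_0)}\le e^{-2\vartheta T},\\
\|Y\|_{L^1(|y|\le r_0)}\le C_hT^{-1/2}e^{-0.8|t-\tau_*|}+e^{-2\vartheta T}.
\end{gathered}
\end{equation}
In particular $\int_\tau^t\|Y\|^2=o_T(1)$. This closes the argument, and it keeps $\sx_0,\sx_1,\sy_0$ below $60$. From \eqref{eqS} and Step 2 we now get
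\begin{equation}\label{Sb}
\sS_0(t)\le C_h\eta e^{-0.8|t-\tau_*|}+C_he^{-T-2\vartheta T}\quad(t\ge1),\qquad \varsigma_0\le C_h\eta .
\end{equation}
Estimates \eqref{def}, \eqref{ext} and \eqref{Sb}, together with \eqref{iz}, give (H4) after the shift.

\medskip
{\it Step 7: the seeds.}
We have $\int_0^t\sx_1^2\le C(L+(t-\tau)_+)$. So \eqref{iy3} gives
$$
\sy_1'\le2\Lambda_1\eta\,e^{C(L+(t-\tau)_+)} .
$$
This improves \eqref{B} if $\vartheta$ is small. Equation \eqref{pt} for $Y_1$, taken at $y=0$, gives $|Y_1(\tau,0)|\ge e^{-CL}\eta/(2\Lambda_1)$. Since $2\Lambda_1e^{CL}\le\Lambda_0$, we obtain (H6) for the new index $0$.

It remains to check that a new seed has been produced. By \eqref{iy3} and \eqref{Sb}, $\sy'_p\le C_h\eta$. By \eqref{eqXY}, \eqref{slave} and Step 1,
$$
Y^+(\tau,0)=c_1c_3\kappa e^{-T}\int_0^\tau e^{-\nu\lambda^{p\alpha}(\tau-t)}u(t)\Big(\int XY\mathsf e\,dy\Big)dt+O(e^{-5T/4}).
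$$
The times $t\le T/8$ contribute $O(e^{-5T/4})$. For $T/8\le t\le\tau$, \eqref{conc} shows that
$$
\int XY\mathsf e\,dy=\big(u(t)+O(T^{-1/4})\big)\int_{|y|\le T^{-1/3}}|Y^*|\,dy+O(T^{-3}).
$$
By \eqref{ext}, the two error terms add $O(C_hT^{-3/4})$ to the time integral. The main term of the integrand is nonnegative, since it contains $u^2$. By \eqref{gauss}, the interval $[\tau_*-1,\tau_*]$ alone contributes at least $chT^{-1/2}$. Hence $|Y_p(\tau,0)|\ge\eta/C_h$. As $\Lambda_{p-1}=L\ge C_h$ for large $T$, condition (H6) holds for the new index $p-1$.
\end{proof}

\section{Proof of Theorems \ref{Thm1} and \ref{Thm2}}

Fix the parameters so that Proposition \ref{step} holds, and let $m$ be given by \eqref{defm}. If $\theta$ solves $\QG$ and $M>0$, then $M\theta(Mt,x)$ solves the equation with symbol $Mm$. So the normalization in \eqref{ell} can be arranged at the end.

\subsection{Initial data.}
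Choose a real radial function $\hat\phi$, smooth and compactly supported in the open unit disc, with
$$
\phi(0)=1,\qquad \|\phi\|^2\le1/\kappa+h^2/10 .
$$
This is possible because $\mathsf e$ can be approximated in $L^2$. In each channel, let $\phi_\rho$ be the envelope whose Fourier coefficients are proportional to the values of $\hat\phi$, normalized by $\phi_\rho(0)=1$. Its norms tend to those of $\phi$ as $\rho\to0$.

For $s\in[1,2]$ we define the datum $\theta^0_s$ in the frame $n=n_0$, with $t_{n_0}=0$, by
$$
X_0=s\phi_\rho,\qquad Y_j=\eta\phi_\rho\quad(0\le j<p).
$$
We add the complex conjugates and set all other modes to zero. The datum is real and even. It is a trigonometric polynomial on $\TT^2$ and a Schwartz function on $\RR^2$. There are no channels of negative index in this frame, so (H3) and (H4) are trivial. Thus (H) holds, with $u_0=s$.

\subsection{Choice of the amplitude.}
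Let $I_{n_0}=[1,2]$. Suppose that $I_n$ is a compact interval and that $t_n(s)$ is continuous on it. Suppose also that the renormalized solution $\theta^{(n)}$ satisfies (H) for $s\in I_n$, and that its amplitude $u_0^{(n)}$ maps $I_n$ continuously onto $[1,2]$.

Apply Proposition \ref{step} and put $t_{n+1}=t_n+\lambda^{-n\alpha}\tau$. The time $\tau_*$ depends continuously on $s$, because $\|Y_0(\tau_*)\|>0$. Hence $t_{n+1}$ and $u_0^{(n+1)}$ are continuous on $I_n$. For small $h$, formula \eqref{map} shows that
$$
u_0^{(n)}=1\ \Longrightarrow\ u_0^{(n+1)}<1,\qquad u_0^{(n)}=2\ \Longrightarrow\ u_0^{(n+1)}>2 .
$$
So there is a compact interval $I_{n+1}\subset I_n$ which $u_0^{(n+1)}$ maps onto $[1,2]$. This completes the induction.

\subsection{Blow-up.}
Take $s\in\bigcap_nI_n$. The corresponding solution is smooth on $[0,t_n]$ for every $n$, and
$$
T^*:=\lim t_n\le2T\sum_{n\ge n_0}\lambda^{-n\alpha}<\infty .
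$$
Consider the time $t_n$. The Cauchy--Schwarz inequality in frequency gives $u_0^2\le(\kappa+o(1))\|X_0\|^2$. So, by (H2), the part of the envelope of $\chi_{X,0}(\DD)\theta^{(n)}$ which lies outside the channel has norm at most $2h$. Its value at the origin is then $O(h)$. In the original variables this gives
$$
|\chi_{X,n}(\DD)\theta(t_n,0)|\ge\tfrac12A_X\lambda^{n(\alpha-\beta)} .
$$
The operators $\chi_{X,n}(\DD)$ are localized at frequency $\lambda^n$, and they are bounded on $L^\infty$ uniformly in $n$. Therefore
$$
\|\theta(t_n)\|_{B^r_{\infty,\infty}}\ge c\,\lambda^{n(r+\alpha-\beta)},
$$
with $c>0$ independent of $n$. The right side tends to infinity for every $r>\beta-\alpha$. This proves Theorem \ref{Thm2} (1), and Theorem \ref{Thm1} is the case $\beta=1$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{AH} H. Abidi and T. Hmidi, {\it On the global well-posedness of the critical quasi-geostrophic equation}, SIAM J. Math. Anal. 40 (2008), 167--185.

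\bibitem{CV} L. Caffarelli and A. Vasseur, {\it Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation}, Ann. of Math. 171 (2010), 1903--1930.

\bibitem{CLNZ} K. Chen, H. Li, Q.-H. Nguyen and P. Zhang, {\it Failure of analyticity-radius growth in energy-canceling fluid models}, arXiv:2609.05023.

\bibitem{CDP} A. Cheskidov, M. Dai and S. Palasek, {\it Cascade mechanisms for Navier--Stokes blow-up}, arXiv:2609.26790.

\bibitem{CMT} P. Constantin, A. Majda and E. Tabak, {\it Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}, Nonlinearity 7 (1994), 1495--1533.

\bibitem{CVi} P. Constantin and V. Vicol, {\it Nonlinear maximum principles for dissipative linear nonlocal operators and applications}, Geom. Funct. Anal. 22 (2012), 1289--1321.

\bibitem{CW} P. Constantin and J. Wu, {\it Behavior of solutions of 2D quasi-geostrophic equations}, SIAM J. Math. Anal. 30 (1999), 937--948.

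\bibitem{CC} A. C\'ordoba and D. C\'ordoba, {\it A maximum principle applied to quasi-geostrophic equations}, Comm. Math. Phys. 249 (2004), 511--528.

\bibitem{DKSV} M. Dabkowski, A. Kiselev, L. Silvestre and V. Vicol, {\it Global well-posedness of slightly supercritical active scalar equations}, Anal. PDE 7 (2014), 43--72.

\bibitem{Fr} U. Frisch, S. Kurien, R. Pandit, W. Pauls, S. S. Ray, A. Wirth and J.-Z. Zhu, {\it Hyperviscosity, Galerkin truncation, and bottlenecks in turbulence}, Phys. Rev. Lett. 101 (2008), 144501.

\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg, {\it Global well-posedness for the critical 2D dissipative quasi-geostrophic equation}, Invent. Math. 167 (2007), 445--453.

\bibitem{Mil} E. Miller, {\it Finite-time blowup for the Fourier-restricted Euler and hypodissipative Navier--Stokes model equations}, arXiv:2307.03434.

\bibitem{Pal} S. Palasek, {\it Finite-time blow-up in an elementary model of the 3D Navier--Stokes equations}, arXiv:2605.13827.

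\bibitem{Res} S. Resnick, {\it Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.

\bibitem{Tao1} T. Tao, {\it Finite time blowup for an averaged three-dimensional Navier--Stokes equation}, J. Amer. Math. Soc. 29 (2016), 601--674.

\bibitem{Tao2} T. Tao, {\it Finite time blowup for Lagrangian modifications of the three-dimensional Euler equation}, Ann. PDE 2 (2016), Art. 9.

\end{thebibliography}

\end{document}
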